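\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}

\begin{document}

\title[An entropy potential for local random matrix products]{An entropy potential for products of local random matrices with arbitrary algebraic constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider products of random matrices with finite range couplings on the lattice $(\Z/L\Z)^D$. The entries are arbitrary rational functions of nearby independent variables with a regular law. No entry need be independent of the others, so conservation laws and symplectic constraints are allowed. We prove that the Lyapunov spectrum has a limiting distribution as $L\to\infty$, the long time limit being taken first. This answers Ruelle's large volume question for a class which includes the momentum conserving oscillator chain. We also prove for this class the entropy potential conjecture of Lepri, Politi and Torcini: the temporal and spatial Lyapunov spectra are the partial derivatives of one convex function. The same function governs the stability exponents. For a law with atoms the limit can fail to exist.
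\end{abstract}

\maketitle

\section{Introduction}

Let $A_1,A_2,\dots$ be a stationary ergodic sequence of $d\times d$ random matrices with $\langle\log^+\|A_1\|\rangle<\infty$, and put $P_N=A_N\cdots A_1$. By the theorem of Furstenberg and Kesten \cite{FK60}, applied to exterior powers, there are constants $\mu_1\ge\dots\ge\mu_d\ge-\infty$ such that
\begin{equation}\label{FK}
\frac1N\log\|\wedge^kP_N\|\to\mu_1+\dots+\mu_k
\end{equation}
almost surely and in expectation. These are the Lyapunov exponents. The numbers $\lambda_k=N^{-1}\log|\zeta_k|$, with $\zeta_k$ the eigenvalues of $P_N$, are the stability exponents \cite{GSO87}.

For isotropic ensembles, such as Gaussian and truncated unitary matrices, the exponents and their variances are known explicitly \cite{Ne86,Fo15}, and their distribution for large $d$ can be read off. Large $d$ limits have also been found for matrices with independent entries \cite{IN92,HJ25} and for fully connected neural networks \cite{Cl26}. In all these cases each degree of freedom interacts with every other.

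The large volume question of Ruelle \cite{Ru82} concerns local interactions. Does the number of exponents above a given level, divided by the volume, converge as the volume grows? Numerical evidence for oscillator chains was given in \cite{LPR86}. Paladin and Vulpiani \cite{PV86} and Eckmann and Wayne \cite{EW88} modelled such chains by products of independent matrices, the basic example being
\begin{equation}\label{chain}
\psi(t,x)=2\psi(t-1,x)-\psi(t-2,x)+\sum_{y\sim x}\kappa_t(x,y)\big(\psi(t-1,y)-\psi(t-1,x)\big).
\end{equation}
Here $x\in(\Z/L\Z)^D$, and the spring constants $\kappa_t(x,y)=\kappa_t(y,x)$ are independent and identically distributed. In \cite{EW88} the spectrum is computed under an isotropy hypothesis, which the authors note does not always hold. We know of no proof that the limit exists for (\ref{chain}).

The closest rigorous results we know are those of Sinai \cite{Si96} and of Bowen, Hayes and Lin \cite{BHL21}, in which the volume is made infinite before the time. In Ruelle's order a perturbation travels round the system infinitely often, and the usual argument of cutting a large system into pieces fails. For example, with $S$ the cyclic shift, the constant matrix $1+S$ has exponents $\log|1+e^{2\pi ik/L}|$, but on deleting one off-diagonal entry they all become zero.

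A more detailed picture was proposed by Lepri, Politi and Torcini \cite{LPT96,LPT97}. One can prescribe the growth rate of a perturbation in space and count exponents in time, or prescribe the growth rate in time and count exponents in space. On the basis of solvable cases and simulations, they conjectured that the two integrated densities are the partial derivatives of one function, the entropy potential.

Our aim is to prove both the existence of the limit and this conjecture, with no assumption on where the randomness enters the matrices. We construct a convex function $\Phi$ such that, for perturbations with spatial growth rate $g'$,
\begin{equation}\label{intro}
\lim_{L\to\infty}L^{-D}\#\{k:\mu_k>\gamma\}=-\frac{\partial}{\partial\gamma}\Phi(\gamma,g')
\end{equation}
wherever the derivative exists. The other partial derivatives of $\Phi$ give the spatial spectra. The precise statement is Theorem \ref{main}. The generality is needed already for (\ref{chain}), where symmetry and momentum conservation make each entry a function of the others.

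In Section \ref{S2.2} we express the exponents through the determinant of the evolution equation on a space-time torus. In Section \ref{S2.3} we show that independent noise nearly maximises the mean logarithm of this determinant, among all fields which look independent locally. A lower bound for a large system can therefore be obtained by copying a small one. Section \ref{S3} shows how to do this when the two sizes have no common factor. Examples, a counterexample for atomic laws, and remaining questions are in Section \ref{S4}.

\section{Local ensembles and space-time determinants}

\subsection{The ensembles and the main result}\label{S2.1}

Call a probability measure $\pi$ on $\R^\nu$ \emph{regular} if for each $\Delta$ there are $s,K>0$ such that
\begin{equation}\label{reg}
\langle|f|^{s}\rangle\,\langle|f|^{-s}\rangle\le K
\end{equation}
for every complex polynomial $f$ of degree at most $\Delta$ which is not zero $\pi$-almost everywhere. Gaussian measures and Haar measure on $U(n)$ or $SO(n)$ are regular; see Section \ref{S4.1}.

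Let $D\ge1$ and $q=D+1$. Write points of $\Z^q$ as $p=(t,x)$, number the coordinates $0,\dots,D$, and use the supremum norm. Let $U\subset\Z^q$ consist of $0$ and a finite non-empty set of vectors with $u_0<0$. Choose an integer $R\ge\max_{u\in U}|u|$. Given independent variables $\omega_p$ of law $\pi$, we consider the equation
\begin{equation}\label{eq}
\sum_{u\in U}c_u(p)\,\psi(p+u)=0,\qquad\psi(p)\in\C^m.
\end{equation}
The entries of the $m\times m$ matrices $c_u(p)$ are fixed complex polynomials in the variables $\omega_{p+y}$, $|y|\le R$. We assume only that $\det c_0(p)\ne0$ almost surely, so that (\ref{eq}) can be solved forward in time. Rational coefficients are included, by clearing denominators.

Write $g=(\gamma,g')\in\R\times\R^D$. Take $\omega$ to be $L$-periodic in $x$ and otherwise independent, and require $e^{-g'\cdot x}\psi(t,x)$ to be $L$-periodic in $x$. Then (\ref{eq}) is a recurrence in $t$. Its companion matrices are the $A_t$, and we denote their Lyapunov exponents by $\mu_k(L,g')$. Ordinary periodic boundary conditions correspond to $g'=0$. To define the stability exponents $\lambda_k(N,L,g')$ of $P_N$ we also take $\omega$ to be $N$-periodic in $t$. This makes no difference if $A_t$ involves only the variables at time $t$.

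\begin{theorem}\label{main}
Let $\pi$ be regular. There is a convex function $\Phi:\R^q\to[0,\infty)$ such that the following hold for every $g=(\gamma,g')$.

\smallskip\noindent
{\rm (i)} As $L\to\infty$,
\begin{equation}\label{FL}
F_L(g):=L^{-D}\sum_k\big(\mu_k(L,g')-\gamma\big)^+\to\Phi(g).
\end{equation}
In particular (\ref{intro}) holds wherever the derivative exists. Moreover $F_L(g)\le\Phi(g)+CL^{-1/2}$ for all $L>2R$, with $C$ independent of $g$ and $L$.

\smallskip\noindent
{\rm (ii)} Let $1\le i\le D$. Suppose that exactly one $u^*\in U$ maximises $u_i$, and that $\det c_{u^*}\ne0$ almost surely. Take $\omega$ and $e^{-g\cdot p}\psi(p)$ to be $L$-periodic in all coordinates but the $i$-th, time included. Let $\tilde\mu_k$ be the Lyapunov exponents of (\ref{eq}) as a recurrence in $x_i$. Then, wherever the derivative exists,
\begin{equation}\label{spatial}
\lim_{L\to\infty}L^{-D}\#\{k:\tilde\mu_k>g_i\}=mu_i^*-\frac{\partial}{\partial g_i}\Phi(g).
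\end{equation}

\smallskip\noindent
{\rm (iii)} As $\gcd(N,L)\to\infty$, with no condition on $N/L$,
$$
L^{-D}\sum_k\big(\lambda_k(N,L,g')-\gamma\big)^+\to\Phi(g)\qquad\text{in mean square}.
$$
\end{theorem}

From here on $C$ denotes a constant depending only on $\pi$, $D$, $m$, $R$ and the degrees of the $c_u$. Integrals over angles are normalised to have total mass one.

\subsection{Known results}\label{S2.2}

The \emph{width} $w(\Gamma)$ of a subgroup $\Gamma\subset\Z^q$ is the least norm of a non-zero element. All subgroups below have width greater than $2R$. Suppose that $\Gamma$ has finite index $n$, that $\omega$ is $\Gamma$-periodic, and that $z=g+i\theta\in\C^q$. On functions $\Z^q/\Gamma\to\C^m$ define
$$
(H_\Gamma(\omega,z)\psi)(p)=\sum_{u\in U}e^{z\cdot u}c_u(p)\psi(p+u),
$$
and put
$$
Q_\Gamma(\omega,z)=\frac{\det H_\Gamma(\omega,z)}{\prod_{p\in\Z^q/\Gamma}\det c_0(p)},\qquad
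h_\Gamma(\omega,z)=\frac1n\log|Q_\Gamma(\omega,z)|.
$$
With the $\omega_p$, $p\in\Z^q/\Gamma$, independent, and with $\Gamma(N,L)=N\Z\times L\Z^D$, set
\begin{align*}
\Phi_\Gamma(g)&=\Big\langle\int h_\Gamma(\omega,g+i\theta)\,d\theta\Big\rangle,\\
S_{N,L}(g)&=\Big\langle\int h_{\Gamma(N,L)}\big(\omega,g+i(\theta_0,0)\big)\,d\theta_0\Big\rangle.
\end{align*}
Thus $\Phi_\Gamma$ is averaged over all phases, and $S_{N,L}$ over the temporal phase only. The function $\Phi_\Gamma$ is convex, being a torus average of plurisubharmonic functions. It is a mean Ronkin function, as used for periodic dimer models in \cite{KOS06}. Lemma \ref{conc} below shows that $\log|\det c_0|$ is integrable, so by Hadamard's inequality $\Phi_\Gamma(g)$ is bounded above independently of $\Gamma$. We need four standard facts.

\smallskip
\emph{Jensen's formula.} $Q_\Gamma$ is a polynomial in $e^{-z_0}$ of degree at most $mRn$, with constant term $1$. Factorising it shows that, for all values of the other variables,
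\begin{equation}\label{jensen}
\int h_\Gamma\,d\theta_0\ge0,\qquad\int(h_\Gamma^-)^2\,d\theta_0\le C,
\end{equation}
and that the first integral is $C$-Lipschitz in $\gamma$.

\smallskip
\emph{Floquet decomposition.} Let $\Gamma^\perp$ be the finite group of $\vartheta\in(\R/2\pi\Z)^q$ such that $e^{i\vartheta\cdot v}=1$ for all $v\in\Gamma$. Conjugation by $e^{i\vartheta\cdot p}$ shows that $Q_\Gamma$ is invariant under $z\mapsto z+i\vartheta$ for $\vartheta\in\Gamma^\perp$. If $\Gamma'\subset\Gamma$ and $\omega$ is $\Gamma$-periodic, decomposing under the translations in $\Gamma$ gives
\begin{equation}\label{floquet}
h_{\Gamma'}(\omega,z)=\frac1{|\Gamma'^\perp|}\sum_{\vartheta\in\Gamma'^\perp}h_\Gamma(\omega,z+i\vartheta).
\end{equation}

\smallskip
\emph{Mahler's inequality.} A Laurent polynomial $f$ with $j$ non-zero roots satisfies $\log|f(1)|\le\int\log|f(e^{i\alpha})|\,d\alpha+j\log2$. By the invariance just noted, for $l=1,\dots,D$ the function $Q_{\Gamma(N,L)}$ is a Laurent polynomial in $e^{iL\theta_l}$ with degrees between $-mRn/L$ and $mRn/L$. Applying the inequality for each $l$ in turn gives
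\begin{equation}\label{mahler}
S_{N,L}(g)\le\Phi_{\Gamma(N,L)}(g)+C/L.
\end{equation}

\smallskip
\emph{Transfer matrices.} Call a homomorphism $\tau:\Z^q\to\Z$ \emph{time-like} if $\tau(u)<0$ for all $u\in U\setminus\{0\}$. We also regard $\tau$ as an integer vector. Call a subgroup $\Sigma$ of rank $D$ \emph{space-like} if it lies in the kernel of a time-like $\tau$, which we may take to be onto. Then $\Z^q/\Sigma\cong\Z\times G$, where the first coordinate is $\tau$ and $G=\ker\tau/\Sigma$ is finite.

For $\Sigma$-periodic $\omega$ and $\psi$, equation (\ref{eq}) with coefficients $e^{z\cdot u}c_u$ is a recurrence along the layers $\{j\}\times G$. Its companion matrices $T_j$ depend only on the noise in the layers $j-R',\dots,j+R'$, where $R'$ depends on $\tau$ and $R$. If $\Gamma=\Sigma+\Z v$ with $\tau(v)=N>0$, and $\omega$ is $\Gamma$-periodic, then $T_{j+N}=\sigma^{-1}T_j\sigma$ for a permutation matrix $\sigma$ given by a translation of $G$. Block elimination in the cyclic system gives
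\begin{equation}\label{transfer}
Q_\Gamma(\omega,z)=\det(1-\sigma T_N\cdots T_1).
\end{equation}
Replacing $z$ by $z+\alpha\tau$ multiplies the eigenvalues $\zeta_k$ of $\sigma T_N\cdots T_1$ by $e^{-N\alpha}$. Hence
\begin{equation}\label{eig}
\int h_\Gamma(\omega,z+i\alpha\tau)\,d\alpha=\frac1{N|G|}\sum_k\log^+|\zeta_k|.
\end{equation}
Identities of this type are familiar for the Anderson model \cite{Mo09}. Taking $\tau(p)=t$ shows that $S_{N,L}(g)$ is the mean of the sum in Theorem \ref{main}(iii).

\subsection{A comparison inequality}\label{S2.3}

Regularity of $\pi$ is used only through the following lemma.

\begin{lemma}\label{conc}
Let $f$ be a polynomial in $n$ independent variables of law $\pi$, of degree at most $\Delta$ in each, and not almost surely zero. Then $f\ne0$ almost surely, $\log|f|$ has variance at most $C'n$, and
\begin{equation}\label{mgf}
\log\langle|f|^s\rangle\le s\langle\log|f|\rangle+C'ns^2\qquad(0<s\le s_0).
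\end{equation}
Here $s_0\le1$ and $C'$ depend only on $\pi$ and $\Delta$.
\end{lemma}

\noindent Proof. \quad
Let $E_i$ denote integration over the $i$-th variable. By (\ref{reg}), each section of $\{f=0\}$ in one variable has measure $0$ or $1$. The indicator of this set is thus fixed by every $E_i$, so it is almost surely constant, and therefore zero.

Put $Z=\log|f|$, whose positive part is integrable. By (\ref{reg}) and Jensen's inequality, $E_i\,e^{s_1|Z-E_iZ|}\le2K$ for some $s_1>0$. The martingale differences $E_{i+1}\cdots E_n(Z-E_iZ)$ sum to $Z-\langle Z\rangle$, and by Jensen's inequality again they satisfy the same conditional bound. Each therefore has bounded variance, and has conditional moment generating function at most $e^{C's^2}$ for $|s|\le s_1/2$. Adding the variances and multiplying the generating functions completes the proof. \hfill$\square$

\begin{prop}\label{compare}
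Let $\ell\ge R$ be an integer, and let $\Gamma$ have finite index and width greater than $2\ell$. Let $\omega$ be independent on $\Z^q/\Gamma$. Let $\omega'$ be any random $\Gamma$-periodic field whose values in each ball of radius $\ell$ are independent with law $\pi$. Then for every $z$
$$
\langle h_\Gamma(\omega',z)\rangle\le\langle h_\Gamma(\omega,z)\rangle+C\ell^{-1/2}.
$$
\end{prop}

\noindent Proof. \quad
The mean of $\log|\det c_0(p)|$ is the same for both fields, so it suffices to compare the values of $f=\det H_\Gamma(\cdot,z)$. Each variable occurs in a bounded number of rows, so $f$ has degree at most $C$ in each variable. If $f(\omega)=0$ almost surely then $f$ vanishes on $(\operatorname{supp}\pi)^n$ and both sides are $-\infty$. We suppose otherwise.

We first partition the torus, using a device from \cite{CKR05}. Order its points at random, and assign each point to the first point in its ball of radius $\ell$. Two points at distance at most $2R$ are assigned differently only if the first point of the union of their balls lies outside the intersection. This has probability at most $C/\ell$. Call a point of a block a boundary point if it is within $2R$ of another block. We conclude that there is a fixed partition into blocks $B_j$, each inside a ball of radius $\ell$, whose numbers $b_j$ of boundary points satisfy $\sum_jb_j\le Cn/\ell$.

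Let $\mathcal V_j$ be the span of the functions on $(\operatorname{supp}\pi)^{B_j}$ obtained from $f$ by fixing the variables outside $B_j$. We claim that
\begin{equation}\label{dim}
d_j:=\dim\mathcal V_j\le C^{b_j}.
\end{equation}
Let $I$ be the set of rows at points more than $R$ from the complement of $B_j$, and use the Laplace expansion
$$
f=\sum_J\pm\det H_{I,J}\,\det H_{I^c,J^c}.
$$
The first factors involve only variables in $B_j$. In a non-zero term, $J$ consists of columns at points of $B_j$. It also contains all the columns at non-boundary points of $B_j$, since these meet only rows in $I$. So there are at most $2^{mb_j}$ such terms. The second factors involve the variables of $B_j$ only at boundary points, with bounded degree in each. Expanding them into monomials in those variables proves (\ref{dim}).

Next we use the maximal determinant argument of Auerbach's lemma. Fix $0<s\le s_0$. Choose $\phi_1,\dots,\phi_{d_j}$ in the compact set $\{\phi\in\mathcal V_j:\langle|\phi|^s\rangle=1\}$ so that their determinant in some fixed basis has maximal modulus. By Cramer's rule, every element of this set is a combination of the $\phi_i$ with coefficients of modulus at most one. Since $s\le1$, the function $W_j=\sum_i|\phi_i|^s$ satisfies
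$$
\langle W_j\rangle=d_j,\qquad|\phi|^s\le W_j\,\langle|\phi|^s\rangle\quad\text{pointwise, for all }\phi\in\mathcal V_j.
$$
Applying this to one block after another gives
$$
|f(\omega')|^s\le\langle|f(\omega)|^s\rangle\prod_jW_j(\omega'|_{B_j}).
$$
Each $\omega'|_{B_j}$ has the product law, so $\langle\log W_j(\omega'|_{B_j})\rangle\le\log d_j$. Taking logarithms and using (\ref{mgf}) and (\ref{dim}), we obtain
$$
\langle\log|f(\omega')|\rangle\le\langle\log|f(\omega)|\rangle+Cn\Big(s+\frac1{s\ell}\Big).
$$
Now put $s=s_0\ell^{-1/2}$. \hfill$\square$

\medskip
Let $\Gamma'\subset\Gamma$ have finite index. Apply the proposition on $\Z^q/\Gamma'$, with $\omega'$ the lift of an independent field on $\Z^q/\Gamma$ and $\ell=\lfloor(w(\Gamma)-1)/2\rfloor$. Integrating over $\theta$ and using (\ref{floquet}) gives
\begin{equation}\label{cover}
\Phi_{\Gamma'}(g)\ge\Phi_\Gamma(g)-Cw(\Gamma)^{-1/2}.
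\end{equation}

\section{Construction of the potential}\label{S3}

The bound (\ref{cover}) compares a torus only with its covers, and only after averaging over spatial phases. We remove both restrictions by passing to helical boundary conditions. The analogous reduction to one variable for Mahler measures is due to Boyd and Lawton \cite{La83}.

\subsection{Long cylinders}

We begin with a form of the equality of Lyapunov and stability exponents in fixed dimension. For independent invertible matrices stronger results are in \cite{AS21}. Our matrices may be dependent and singular, so we give a proof. It uses the rank one approximation that underlies the avalanche principle \cite{GS01}.

\begin{lemma}\label{cyl}
Let $\Sigma$ be space-like, and let $\mu_k^\Sigma(z)$ be the Lyapunov exponents of the $T_j$ when the layers are independent. If $\Gamma=\Sigma+\Z v$ and $N=\tau(v)\to\infty$, the mean of (\ref{eig}) tends to $|G|^{-1}\sum_k\mu_k^\Sigma(z)^+$. Consequently
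$$
\Phi_{\Sigma+\Z v}(g)\to\Phi_\Sigma(g):=\frac1{|G|}\int\sum_k\mu^\Sigma_k(g+i\theta)^+\,d\theta,
$$
and $S_{N,L}(g)\to F_L(g)$ as $N\to\infty$ with $L$ fixed.
\end{lemma}

\noindent Proof. \quad
Put $\mu=\sum_k\mu_k^\Sigma(z)^+$. Write $\sigma T_N\cdots T_1=X_3X_2X_1$, where each $X_i$ has $N/3+O(1)$ factors and $X_3$ includes $\sigma$. Read indices modulo $3$. Up to multiplication by $\sigma$, each $X_i$ and each $X_{i+1}X_i$ is a product of at most $2N/3+O(1)$ consecutive $T_j$. For large $N$ it thus has the same law as for independent layers, and (\ref{FK}) applies.

For the upper bound, use $\sum_k\log^+|\zeta_k|\le\sum_{i=1}^3\max_{k\ge0}\log\|\wedge^kX_i\|$. The maximum is non-negative and subadditive, so by the subadditive ergodic theorem the mean of the RHS is $N\mu+o(N)$.

For the lower bound, let $k$ be the number of positive exponents. We may suppose $k\ge1$. Put $Y_i=\wedge^kX_i$. There is a gap after the $k$-th exponent, so for some $c>0$, with probability tending to one,
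$$
\|Y_i\|=e^{N\mu/3+o(N)},\quad\|Y_{i+1}Y_i\|=e^{2N\mu/3+o(N)},\quad
\frac{Y_i}{\|Y_i\|}=x_iy_i^\dagger+O(e^{-cN}),
$$
where $x_i,y_i$ are unit vectors. These relations force $|y_{i+1}^\dagger x_i|=e^{o(N)}$ for all three $i$. Hence $|\operatorname{Tr}Y_3Y_2Y_1|=e^{N\mu+o(N)}$. This trace is the $k$-th elementary symmetric function of the eigenvalues, so $\sum_j\log^+|\zeta_j|\ge N\mu-o(N)$ with probability tending to one. The sum is non-negative, so the bound passes to the mean.

The statement on $\Phi_{\Sigma+\Z v}$ follows by dominated convergence. That on $S_{N,L}$ is the case $\Sigma=\{0\}\times L\Z^D$, $z=g$. \hfill$\square$

\medskip
Taking $v\in\Gamma$ and using (\ref{cover}), we see that for $\Gamma$ of finite index
\begin{equation}\label{cover2}
\Phi_\Sigma(g)\ge\Phi_\Gamma(g)-Cw(\Gamma)^{-1/2}\qquad\text{for every space-like }\Sigma\subset\Gamma.
\end{equation}

\subsection{From a torus to a helix}

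Call a space-like $\Sigma$ \emph{helical} if $\Sigma=\ker\tau$, so that each layer is a single site.

\begin{lemma}\label{helix}
Given $g$ and a subgroup $\Gamma$ of finite index and width $w$, there is a helical $\Sigma$ with $w(\Sigma)\ge w$ and $\Phi_\Sigma(g)\ge\Phi_\Gamma(g)-Cw^{-1/2}$.
\end{lemma}

\noindent Proof. \quad
By (\ref{cover2}), $\Sigma=\Gamma\cap(\{0\}\times\Z^D)$ satisfies both inequalities. Its group $G$ needs at most $D$ generators. It suffices to show that this number, if positive, can be lowered at a cost $Cw^{-1/2}$ while the width stays at least $w$.

Write $\Z^q/\Sigma\cong\Z\times\Z/b\Z\times G'$, where $G'$ needs fewer generators than $G$. Let $v$ represent $(N,1,0)$ and put $\Gamma_1=\Sigma+\Z v$. Then
$$
\Z^q/\Gamma_1\cong\Z/Nb\Z\times G'.
$$
For large $N$ we have $w(\Gamma_1)\ge w$, and $\Phi_{\Gamma_1}(g)\ge\Phi_\Sigma(g)-w^{-1/2}$ by Lemma \ref{cyl}.

Lift the projection $\Z^q\to\Z/Nb\Z$ to a homomorphism $\tau_1:\Z^q\to\Z$. Adding a large multiple of $p\mapsto Nbt$ makes the lift time-like. Let $\Sigma_1$ be the kernel of the map $\Z^q\to\Z\times G'$ formed from $\tau_1$ and the projection to $G'$. Then $\Sigma_1$ is space-like and lies in $\Gamma_1$, so (\ref{cover2}) applies. The torsion subgroup of $\Z^q/\Sigma_1$ embeds in $G'$, and so needs fewer generators than $G$. \hfill$\square$

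\subsection{Closing the helix at any length}

Fix a helical $\Sigma=\ker\tau$, and put $\Gamma_a=\tau^{-1}(a\Z)$. A $\Sigma$-periodic field is now a sequence of letters from $\operatorname{supp}\pi$, and a $\Gamma_a$-periodic field is the repetition of a word $\xi=\xi_1\cdots\xi_a$. To reach a period not divisible by $a$ we shall insert one defect into such a sequence. We must show that the defect does not change the growth rate.

Suppose that $c_0$ is invertible along the periodic sequence, and let $T=T_a\cdots T_1$. Call $(\xi,z)$ \emph{hyperbolic} if $T$ has no eigenvalue of modulus one. In that case let $k$ be the number of eigenvalues outside the unit circle, and let $\Lambda$ be their product. Then $\Lambda$ is a simple eigenvalue of $\wedge^kT$, and all other eigenvalues of $\bigoplus_j\wedge^jT$ have smaller modulus. Let $\mathbf l,\mathbf r$ be left and right eigenvectors for $\Lambda$, with $\mathbf l\,\mathbf r=1$.

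The matrices $\hat T_j=(\det c_0(j))^k\wedge^kT_j$ are polynomials in the letters. For a word $\eta$, form the sequence $\cdots\xi\xi\eta\xi\xi\cdots$. Let $X(\eta)$ and $\hat X(\eta)$ be the ordered products of the $T_j$ and of the $\hat T_j$ over the central part $\xi\eta\xi$; the first is defined when $c_0$ is invertible there. Put
$$
\beta(\eta)=\mathbf l\,\hat X(\eta)\,\mathbf r.
$$

\begin{lemma}\label{defect}
There is an $a_0$, depending only on $\tau$ and on (\ref{eq}), with the following property. Let $a>a_0$ be prime and let $(\xi,z)$ be hyperbolic. Then for all sufficiently large $b$, we have $\beta(\eta)\ne0$ for $\pi^{\otimes b}$-almost every $\eta$.
\end{lemma}

\noindent Proof. \quad
Let $\mathcal B$ be the set of lengths of words $\eta$ with $\beta(\eta)\ne0$. As $\beta$ is a polynomial in the letters of $\eta$, by Lemma \ref{conc} it suffices to show that $\mathcal B$ contains all large integers.

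Take $a>2R'$. The product of the $\hat T_j$ over one period is a non-zero multiple of $\wedge^kT$. If $\hat\Lambda$ is its dominant eigenvalue, then $\beta(\xi)=\hat\Lambda^3$, $\beta(\eta\xi)=\hat\Lambda\beta(\eta)$, and
$$
\beta(\eta\,\xi^j\eta')=\hat\Lambda^{j-2}\big(\beta(\eta)\beta(\eta')+o(1)\big)\qquad(j\to\infty).
$$
Hence $\mathcal B+a\subset\mathcal B$, and the residues of $\mathcal B$ form a subgroup of $\Z/a\Z$. Since $a$ is prime, it remains only to exclude the trivial subgroup.

Consider the $a\times a$ matrix
$$
K_{ij}=\beta(\xi_1\cdots\xi_i\,\xi_{j+1}\cdots\xi_a),\qquad0\le i,j<a.
$$
The word here has length $a+i-j$, and equals $\xi$ if $i=j$. If the subgroup were trivial, $K$ would be diagonal and of rank $a$.

On the other hand, the letters to the left of the junction depend only on $i$, and those to its right only on $j$. So $K_{ij}=\mathbf l_j\,Y\,\mathbf r_i$, where $\mathbf r_i$ depends only on $i$, $\mathbf l_j$ depends only on $j$, and $Y$ is the product of the $2R'$ matrices nearest the junction. This $Y$ is a matrix of bounded size, and a polynomial of bounded degree in the $4R'$ nearest letters. Each of its monomials is a function of $i$ times a function of $j$. The rank of $K$ is therefore bounded independently of $a$, $\xi$ and $z$, which is a contradiction for large $a$. \hfill$\square$

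\begin{prop}\label{lower}
For every helical $\Sigma$ and every $g$,
$$
\liminf_{\gcd(N,L)\to\infty}S_{N,L}(g)\ge\Phi_\Sigma(g)-Cw(\Sigma)^{-1/2}.
$$
\end{prop}

\noindent Proof. \quad
Put $\ell=\lfloor(w(\Sigma)-1)/2\rfloor$. The map $\tau$ is injective on each ball of radius $\ell$. Let $a>a_0$ be a prime so large that the image of such a ball lies among $a$ consecutive integers. By Lemma \ref{cyl}, $\Phi_{\Gamma_a}\to\Phi_\Sigma$ as $a\to\infty$, so it suffices to prove the bound with $\Phi_{\Gamma_a}$ in place of $\Phi_\Sigma$. Both sides are Lipschitz in $\gamma$, so we may fix $g'$ and prove it for almost every $\gamma$.

We first choose $\gamma$. For fixed $\xi$, let $\mathcal Z$ be the set of $(\gamma,\theta)$ at which $Q_{\Gamma_a}(\xi,z)=0$. In the variables $e^{-z_0},e^{i\theta_1},\dots,e^{i\theta_D}$ it is semialgebraic. Its fibres over $(\theta_1,\dots,\theta_D)$ are finite, because $Q_{\Gamma_a}$ has constant term $1$ in $e^{-z_0}$. So $\dim\mathcal Z\le D$. By (\ref{transfer}), hyperbolicity fails only if $(\gamma,\theta+\alpha\tau)\in\mathcal Z$ for some real $\alpha$. These points form a set of dimension at most $D+1$ in a space of dimension $D+2$. By Fubini's theorem, for almost every $\gamma$ the pair $(\xi,z)$ is hyperbolic for almost all $(\xi,\theta)$. Fix such a $\gamma$.

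We now define the comparison field. Let $M=\gcd(N,L)$ tend to infinity, as we may assume, within one residue class modulo $a$. Fix $b\ge a$ in that class and write $M=Ja+b$. Let $\xi$ and $\eta$ be independent words of lengths $a$ and $b$, with independent letters of law $\pi$. Let $\omega'$ be the $\Gamma_M$-periodic field given by the word $\xi^J\eta$. Any $a$ consecutive letters of $\omega'$ are independent, so $\omega'$ is independent on each ball of radius $\ell$.

Since $\Gamma(N,L)\subset M\Z^q\subset\Gamma_M$, Proposition \ref{compare} and (\ref{floquet}) give
\begin{equation}\label{step}
S_{N,L}(g)\ge\Big\langle\int h_{\Gamma_M}(\omega',g+i\theta)\,d\rho_L(\theta)\Big\rangle-C\ell^{-1/2}.
\end{equation}
Here $\rho_L$ makes $\theta_0$ uniform on the circle and the other angles uniform on the multiples of $2\pi/L$. As $L\ge M\to\infty$, it converges weakly to $d\theta$.

Fix $\xi$ and $\eta$, and let $\mathcal O_b$ be the set of $\theta$ for which $(\xi,z)$ is hyperbolic and $\beta(\eta)\ne0$. It is open, since the spectral projection $\mathbf r\,\mathbf l$ varies continuously. By (\ref{transfer}) and the expansion $\det(1-Y)=\sum_j(-1)^j\operatorname{Tr}\wedge^jY$,
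$$
Q_{\Gamma_M}(\omega',z)=\det\big(1-X(\eta)T^{J-2}\big)=(-1)^k\Lambda^{J-2}\big(\mathbf l\,(\wedge^kX(\eta))\,\mathbf r+o(1)\big)
$$
locally uniformly on $\mathcal O_b$. The leading coefficient is a non-zero multiple of $\beta(\eta)$. Hence $h_{\Gamma_M}$ converges locally uniformly on $\mathcal O_b$ to $f(\theta):=a^{-1}\log|\Lambda|\ge0$. By (\ref{eig}), $\langle\int f\,d\theta\rangle=\Phi_{\Gamma_a}(g)$.

The remaining angles are controlled by (\ref{jensen}). If $0\le\chi\le1$ is continuous with compact support in $\mathcal O_b$, the Cauchy--Schwarz inequality gives
$$
\int h_{\Gamma_M}\,d\rho_L\ge\int\chi\,h_{\Gamma_M}\,d\rho_L-C\Big(\int(1-\chi)\,d\rho_L\Big)^{1/2}.
$$
Let $M\to\infty$, and then let $\chi$ increase to the indicator of $\mathcal O_b$. The LHS is non-negative by (\ref{jensen}), so Fatou's lemma applies to its mean, and (\ref{step}) yields
$$
\liminf S_{N,L}(g)\ge\Big\langle\int_{\mathcal O_b}f\,d\theta-C|\mathcal O_b^c|^{1/2}\Big\rangle-C\ell^{-1/2}.
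$$
By Lemma \ref{defect} and dominated convergence, $\langle|\mathcal O_b^c|\rangle\to0$ as $b\to\infty$. Letting $b\to\infty$ in its residue class completes the proof. \hfill$\square$

\subsection{Proof of Theorem \ref{main}}

Define
\begin{equation}\label{Phi}
\Phi(g)=\limsup_{w(\Gamma)\to\infty}\Phi_\Gamma(g),
\end{equation}
where $\Gamma$ runs over the subgroups of finite index. This function is finite, non-negative and convex. Lemma \ref{helix}, Proposition \ref{lower} and (\ref{mahler}) show that for every $\Gamma$, with limits taken as $\gcd(N,L)\to\infty$,
$$
\Phi_\Gamma(g)-Cw(\Gamma)^{-1/2}\le\liminf S_{N,L}(g)\le\limsup S_{N,L}(g)\le\Phi(g).
$$
Therefore
\begin{equation}\label{final}
S_{N,L}(g)\to\Phi(g),\qquad\Phi_\Gamma(g)\le\Phi(g)+Cw(\Gamma)^{-1/2}.
\end{equation}

The first statement is convergence of the mean in (iii). Apply Lemma \ref{conc} to the numerator and the denominator of $Q_{\Gamma(N,L)}$ for almost every $\theta_0$. By (\ref{eig}), the variance in (iii) is then at most $C/(NL^D)$. This proves (iii).

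By Lemma \ref{cyl}, $F_L(g)$ is the limit of $S_{N,L}(g)$ as $N\to\infty$ through multiples of $L$. So (\ref{final}) gives (\ref{FL}), and with (\ref{mahler}) it gives $F_L\le\Phi+CL^{-1/2}$. The function $F_L$ is convex in $\gamma$, with right derivative $-L^{-D}\#\{k:\mu_k>\gamma\}$. When convex functions converge, so do their derivatives wherever the limit is differentiable. This proves (i).

For (ii), replace $p$ by $p-u^*$ in (\ref{eq}). The result is an equation of the same form, with $x_i$ as time, $U-u^*$ in place of $U$, and leading coefficient $c_{u^*}$. On any torus its matrix is $e^{-z\cdot u^*}H_\Gamma(\omega,z)$ with the rows permuted. The definition (\ref{Phi}) does not single out any coordinate, so the potential of the new equation is
$$
\tilde\Phi(g)=\Phi(g)-m\,g\cdot u^*+\langle\log|\det c_0|\rangle-\langle\log|\det c_{u^*}|\rangle.
$$
Applying (i) to the new equation gives (\ref{spatial}). \hfill$\square$

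\section{Discussion}\label{S4}

\subsection{Examples}\label{S4.1}

To verify (\ref{reg}) for a law with a finite moment of some positive order, it suffices to show that $\pi(|f|<\epsilon)\le C\epsilon^c$ uniformly on the unit sphere of the polynomials of degree at most $\Delta$, taken modulo those vanishing almost everywhere. For a bounded density on $\R^\nu$ this follows from the Remez inequality, applied on a ball whose radius is a small power of $1/\epsilon$. For a bounded density on a compact connected real analytic submanifold, compactness shows that at each point some derivative of $f$ of bounded order is bounded below, and the standard sublevel set estimate applies.

Theorem \ref{main} thus applies to the chain (\ref{chain}) in every dimension, for any spring constants with a bounded density and a finite moment. It also applies to $\kappa=K\cos\phi$ with $\phi$ uniform, the random phase model of a chain of coupled rotors. For $D=1$ part (ii) holds with $u^*=(-1,1)$. In particular the sum of the positive exponents per site converges to $\Phi(0)$. This sum is the analogue for matrix products of the Kolmogorov--Sinai entropy density.

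The theorem also covers local versions of the ensembles of \cite{Fo15}. Let $A_t$ be a brickwork of independent blocks acting on neighbouring sites, with one period of the brickwork as the unit cell. The blocks may be Gaussian with general covariance, inverse Gaussian, or truncations of Haar distributed elements of $U(n)$, $SO(n)$ or $Sp(n)$. Further examples are the transfer matrices of Schr\"odinger operators on bars of growing cross section with purely off-diagonal or purely magnetic disorder.

\subsection{Failure of the limit for an atomic law}

The hypothesis on $\pi$ cannot be dropped.

\begin{prop}
Let $A_t=\operatorname{diag}(\omega_{t,x})(1-S)$ on $\Z/L\Z$. Suppose $\omega_{t,x}$ takes as values the roots of unity of order a power of two, each with a positive probability depending only on its order. Then $F_L(\gamma,0)$ has no limit for any $\gamma<0$.
\end{prop}

\noindent Proof. \quad
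Let $L$ be a power of two. Almost surely there are $L$ consecutive times at which $\omega_{t,x}=e^{2\pi ix/L}$ for all $x$. The corresponding matrix sends each Fourier mode to a multiple of the next, and annihilates the constant mode. Its $L$-th power is zero, so all exponents are $-\infty$ and $F_L=0$.

Now let $L$ be odd. Modulo a prime above $2$ every $\omega_{t,x}$ equals $1$, so $P_N$ reduces to $(1-S)^N$. This has rank $L-1$, since $X^L-1$ is separable over $\mathbb F_2$. Some fixed minor of $P_N$ of order $L-1$ is therefore always a non-zero algebraic integer. The logarithms of the moduli of its conjugates have non-negative sum, and its law is Galois invariant, so its logarithmic modulus has non-negative mean. By (\ref{FK}), $\mu_1+\dots+\mu_{L-1}\ge0$. Hence $F_L(\gamma,0)\ge|\gamma|(L-1)/L$. \hfill$\square$

\subsection{Remaining questions}

We have not shown that $\Phi$ agrees with the limit obtained from the singular values of $P_N$ when $L\to\infty$ first, which is the order taken in \cite{Si96,BHL21}. The finite size bound in Theorem \ref{main}(i) is one-sided. The condition on $\gcd(N,L)$ in (iii) comes from the use of a single helix, and we do not know whether it can be removed. Finally, the proof needs independent regular noise, so it leaves Ruelle's question open for deterministic dynamics.

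\end{document}
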